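# Proof of disorder-induced superfluidity in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random potential normally works against phase coherence, yet a recent experiment on 36 qutrits indicates that it can turn a Mott insulator into a superfluid. Here we prove that this happens in the thermodynamic limit. We treat the two-dimensional qutrit Bose–Hubbard model at unit filling, with hopping of any fixed, sufficiently large range. Let $U$ be the interaction, $J$ the total hopping per site, and $W$ the width of the disorder. For $W<U-(3+2\sqrt2)J$ the ground state has a charge gap and no condensate. For $W\ge\max(U,20J)$ the disorder-averaged condensate fraction and superfluid stiffness both stay bounded away from zero as the lattice grows. At weak hopping, this places the onset of superfluidity at $W=U-O(J)$. The superfluid statement remains open for nearest-neighbor hopping.

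---

Superfluidity is a property of arbitrarily large systems. A small sample can be coherent from end to end and still belong to an insulating phase whose localization length exceeds its size. The distinction matters most when disorder creates the coherence, because the potential that brings some sites into resonance also scatters the carriers it releases. Google Quantum AI and collaborators observed disorder-enhanced condensation and a sound mode on a $4\times9$ array of qutrits [1], and attributed them to resonant regions that lock together near $W\sim U$. Here we show that such regions lock together over unlimited distances.

We place a qutrit on each site of the torus $(\mathbb Z/L)^2$, with $a_x=|0\rangle\langle1|+\sqrt2\,|1\rangle\langle2|$, and fix the particle number at $N=L^2$. The Hamiltonian is

$$
H=V-T,\qquad V=\sum_x\Big[\epsilon_xn_x+\frac U2n_x(n_x-1)\Big],\qquad T=\sum_{x\ne y}t_{xy}\,a_x^\dagger a_y. \tag{1}
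$$

The $\epsilon_x$ are independent and uniform on $[-W/2,W/2]$. The hopping is $t_{xy}=t=J/z$ for $0<|x-y|_\infty\le R$ and zero otherwise, where $z=(2R+1)^2-1$. Apart from the range, this is the model of Ref. [1]. Our $J$ corresponds to four times the bond amplitude used there.

We use two diagnostics. The condensate fraction is $n_0=\lambda_0/N$, where $\lambda_0$ is the largest eigenvalue of the ground-state correlator $C_{xy}=\langle a_x^\dagger a_y\rangle$. The stiffness is $\rho_s=E''(0)/N$, where $E(\phi)$ is the ground energy after the twist $t_{xy}\to t_{xy}e^{i\phi(x-y)_1}$, with $x-y$ the shortest displacement. An overbar denotes the disorder average.

The phases of disordered lattice bosons were laid out by Fisher *et al.* [2], and Monte Carlo studies support a disorder-induced superfluid [3]. Rigorous results are more limited. Reflection positivity gives condensation of half-filled hard-core bosons [4], but a random potential destroys that property. Other theorems concern infinite-range hopping [5], the limit of infinite coordination number [6], or a one-dimensional Gross–Pitaevskii limit [7]. Two recent preprints go further. One proves condensation in the clean, dilute, three-dimensional hard-sphere gas [8]. The other proves order in the half-filled fermionic Hubbard model, allowing weakly nonuniform hopping in three or more dimensions [9]. To our knowledge, neither a condensate nor a positive stiffness has been proved in the thermodynamic limit for a finite-range Bose–Hubbard model in a random potential.

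We first identify the insulator.

**Theorem 1.** *Let $g=U-W>(3+2\sqrt2)J$. For every potential with $|\epsilon_x|\le W/2$, the sector ground energies $E_m$ and the unit-filling ground state satisfy*

$$
E_{N+1}+E_{N-1}-2E_N\ge\sqrt{g^2-6gJ+J^2},\qquad n_0\le\frac{4}{N\,[1-(3+2\sqrt2)J/g]^2}.
$$

*This holds on every connected graph with $N$ sites and symmetric $t_{xy}\ge0$ such that $\sum_yt_{xy}\le J$.*

A Mott phase of the clean qutrit model was established in Ref. [10]. Theorem 1 supplies explicit constants that are uniform in the range and the potential. Our main result is that stronger disorder makes the same system superfluid.

**Theorem 2.** *Let $U,J>0$ and $W\ge\max(U,20J)$. There are $c>0$ and $R_0<\infty$, depending only on $U,J,W$, such that for every fixed $R\ge R_0$ and all sufficiently large $L$,*

$$
\overline{n_0}\ \ge\ \frac1{N^2}\sum_{x,y}\overline{C_{xy}}\ \ge\ c,\qquad \overline{\rho_s}\ \ge\ c .
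$$

To see the two results together, fix $J\le U/20$ and a large finite $R$, and vary only the disorder. The system is a gapped insulator for $0\le W\le U-5.83J$ and a superfluid at $W=U$.

The proof of Theorem 2 has three stages.

1. For $W\ge U$, the energies of the $0\to1$ and $1\to2$ transitions fill a whole interval. A logarithmic resonance, familiar from mean-field theories of localized superconductors [11], then forces coherence within one hopping range.
2. Local coherence supplies many worldline jumps whose destinations can be exchanged at no cost. After conditioning, these exchanges form an exact integer-current model with binomial weights.
3. We send one unit of current along a random space-time route. The cost is governed by the encounters between two such routes and does not grow with their length. Open routes give the condensate, and routes around the torus give the stiffness.

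The third stage builds on unpredictable paths [12] and their use in Refs. [13,14]. Its overall design, with joint bounds on defective cells, detours, and a second moment, is that of Ref. [8], although we use no theorem from that work. New here are the local coherence estimate, the reduction to currents, the treatment of quenched disorder with imaginary time as the third direction, and the stiffness bound.

The result has limits. Our $R_0$ is at least exponentially large in $W/J$, so Theorem 2 does not cover the nearest-neighbor device. It concerns zero temperature and disorder averages. We do not derive the phonon dispersion or the Bose glass expected at larger $W$ for fixed $R$. Within these limits, disorder-induced superfluidity is a thermodynamic phase of a local two-dimensional Hamiltonian.

---

# Supplementary Materials

# Part I. Energy Estimates

## S1. Conventions

We write $\preceq$ for entrywise inequality in the occupation basis. The off-diagonal entries of $H$ are nonpositive, so every number sector has a nonnegative ground state. On a connected graph it is unique and strictly positive, by the Perron–Frobenius theorem.

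Let $T_x$ be the part of $T$ on bonds containing $x$. Since $2|C_{xy}|\le\langle n_x+n_y\rangle$, every $m$-particle state obeys

$$
\sum_x\langle T_x\rangle=2\langle T\rangle\le2Jm. \tag{S1}
$$

## S2. The Mott insulator: proof of Theorem 1

Write $a_x=b_x+\sqrt2\,d_x$ with $b=|0\rangle\langle1|$ and $d=|1\rangle\langle2|$. Direct multiplication gives

$$
d_xT_x\preceq\sqrt2\sum_yt_{xy}a_y,\qquad T_xb_x\preceq\sum_yt_{xy}a_y. \tag{S2}
$$

Also $[V,b_x]=-\epsilon_xb_x$ and $[V,d_x]=-(U+\epsilon_x)d_x$. For $W/2<\mu<U-W/2$, define

$$
\Delta_0=\mu-W/2,\qquad\Delta_2=U-W/2-\mu,\qquad\chi(\mu)=\frac1{\Delta_0}+\frac2{\Delta_2}.
$$

Then $\min\chi=(3+2\sqrt2)/g$, and $I=\{\mu:J\chi(\mu)<1\}$ is an open interval of length $\sqrt{g^2-6gJ+J^2}$.

**Charge gap.** Suppose that $\mu=E_m-E_{m-1}$ lies in $I$. Write $(O)=\langle\psi_{m-1}|O|\psi_m\rangle$ for matrix elements between the positive ground states. Evaluating $([H,d_x])$ and $([H,b_x])$ and using (S2) gives

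$$
(U+\epsilon_x-\mu)(d_x)=(d_xT_x-T_xd_x)\le\sqrt2\sum_yt_{xy}(a_y),
$$

$$
(\mu-\epsilon_x)(b_x)=(T_xb_x-b_xT_x)\le\sum_yt_{xy}(a_y).
$$

Hence $0<\max_x(a_x)\le J\chi\max_x(a_x)$, a contradiction.

Now scale the hopping continuously to zero. No increment $E_m-E_{m-1}$ can cross $I$. At zero hopping the increments lie below $I$ for $m\le N$ and above it for $m>N$, so the same holds at the given hopping. This proves the gap bound.

**Absence of a condensate.** Choose $\mu$ to minimize $\chi$. By the previous step, $\mathcal K=H-E_N-\mu(\sum_xn_x-N)$ is positive semidefinite on all sectors, and it annihilates $\psi=\psi_N$. The same commutators give

$$
(\mathcal K+\Delta_2)\,d_x\psi\preceq\sqrt2\sum_yt_{xy}a_y\psi,\qquad(\mathcal K+\Delta_0)\,b_x^\dagger\psi\preceq\sum_yt_{xy}a_y^\dagger\psi.
$$

Let $f\ge0$ be a unit top eigenvector of $C_{xy}$, and write $d_f=\sum_xf_xd_x$, and similarly for $a$ and $b$. Sum the two inequalities against $f$ and pair them with the nonnegative vectors $d_f\psi$ and $b_f^\dagger\psi$. The matrix $t_{xy}$ has norm at most $J$, and $[a_x,a_x^\dagger]\le1$, so

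$$
\|d_f\psi\|\le\frac{\sqrt2J\sqrt{\lambda_0}}{\Delta_2},\qquad\|b_f^\dagger\psi\|\le\frac{J(\sqrt{\lambda_0}+1)}{\Delta_0}.
$$

Since $[b_f^\dagger,b_f]\le1$, we also have $\|b_f\psi\|\le\|b_f^\dagger\psi\|+1$. Therefore $\sqrt{\lambda_0}=\|a_f\psi\|\le J\chi\sqrt{\lambda_0}+2$. ∎

## S3. Local coherence from resonant sites

From here on we assume the hypotheses of Theorem 2. Positive constants $c,C$ depend only on $U,J,W$. We take $R$ large, and then $L$ large depending on $R$.

Put $\ell=\lfloor R/2\rfloor$ and cut the torus into an $L'\times L'$ grid of blocks with sides $\ell-1$ or $\ell$. Sites in equal or adjacent blocks are within hopping range. In each block fix five disjoint sets of $M=\lfloor(\ell-1)^2/5\rfloor$ sites: a *donor set* $D$ and four *acceptor sets* $S^1,\dots,S^4$. Since $z/M\to80$, we have $J/100\le tM\le J$.

Set

$$
\kappa=\frac U{100W},\qquad\delta=\frac\kappa2\,e^{-800W/J}.
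$$

Call $D$ *typical* if, for every interval $I\subset[-W/2,W/2]$, the fraction of its sites with $\epsilon_x\in I$ is within $\delta$ of $|I|/W$. By the Dvoretzky–Kiefer–Wolfowitz inequality [15], $D$ is atypical with probability at most $2e^{-\delta^2M/2}$.

Let $\mathcal G$ be the event that the positive and negative parts of the potential satisfy $\sum_x\epsilon_x^\pm\le0.126\,WN$. Each $\epsilon_x^\pm$ has mean $W/8$, so the probability of $\mathcal G$ tends to one as $L\to\infty$.

**Lemma 1.** *There is $\gamma=\gamma(U,J,W)>0$ with the following property. Assume $\mathcal G$. Let $H'$ be obtained from $H$ by replacing its nonzero amplitudes with any symmetric $t'_{xy}\in[t/2,t]$. Let $D$ be typical, and let $u\notin D$ be within range of all of $D$. Then, in the $N$-particle ground state $\psi'$ of $H'$,*

$$
\langle X_u\rangle\ge4\gamma,\qquad X_u=\sum_{x\in D}t'_{ux}\,(a_u^\dagger a_x+a_x^\dagger a_u).
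$$

*Proof.* **Step 1: the chemical potential outside $D$.** Let $F(m)$ be the $m$-particle ground energy of $H'$ restricted to the complement of $D$, for $N-2M\le m\le N$. Apply $o_y=b_y+d_y$ or $o_y^\dagger$ to a nonnegative ground state. The variational principle gives

$$
[F(m-1)-F(m)]\,\langle o_y^\dagger o_y\rangle\le\epsilon_y^-+\langle T_y\rangle,
$$

$$
[F(m+1)-F(m)-U]\,\langle o_yo_y^\dagger\rangle\le\epsilon_y^++\langle T_y\rangle.
$$

For the first line, the hopping contributes $\langle o_y^\dagger o_yT_y-o_y^\dagger T_yo_y\rangle$, which is at most $\langle T_y\rangle$ by positivity. The second line is analogous.

Sum over $y\notin D$. The sums of $o_y^\dagger o_y$ and $o_yo_y^\dagger$ count nonempty and nonfull sites, and each count is at least $N/2-M$. By (S1), $\mathcal G$, and $J\le W/20$, each right side sums to at most $0.226\,WN$. For large $L$, therefore,

$$
-0.46W\le F(m)-F(m-1)\le U+0.46W,\qquad N-2M<m\le N. \tag{S3}
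$$

**Step 2: an energy gain inside $D$.** List the transition energies $\epsilon_x$ and $\epsilon_x+U$, for $x\in D$, as levels $\eta_1\le\dots\le\eta_{2M}$. Let $\Theta$ be the hopping on bonds that touch $D$. The ground energy of the decoupled Hamiltonian $H'+\Theta$ is

$$
E_{\rm dec}=\min_k\,[F(N-k)+\eta_1+\dots+\eta_k].
$$

Fix a minimizer $k$. By (S3), every level below $-0.46W$ is filled and every level above $U+0.46W$ is empty. Since $D$ is typical, at least $0.03M$ levels are filled and at least $0.03M$ are empty.

Because $W\ge U$, the two bands of levels cover $[-W/2,U+W/2]$. Any subinterval $I$ thus contains at least $M(|I|/W-2\delta)$ levels. For $1\le i\le\kappa M$, it follows that

$$
\eta_{k+i}-\eta_{k+1-i}\le2W(i/M+\delta)<U. \tag{S4}
$$

In particular, all these levels belong to distinct sites.

We build a product state on $D$. Starting from the minimizing configuration, admix the filling of level $k+i$ and the emptying of level $k+1-i$, each on its own site and each with amplitude

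$$
s_i=\frac{\delta}{2(i/M+\delta)}\le\frac12,\qquad 1\le i\le\kappa M.
$$

The mean particle number is still $k$, and its variance is at most $M$. For $M\ge1/\delta$, comparison with an integral gives

$$
A:=\sum_is_i\ge\frac{\delta M}2\ln\frac\kappa{2\delta}=\frac{400\,\delta MW}J.
$$

By (S4), the potential energy rises by at most $W\delta A$. Both sites with index $i$ have $\langle a_x\rangle\ge s_i/2$, so hopping inside $D$ lowers the energy by at least $\frac t2(A^2-2M)\ge2W\delta A-J$.

Tensor each fixed-number component of this state with the outside ground state of complementary particle number. Hopping between the two regions has zero expectation in each product. Averaging the resulting trial energies and using (S3), we bound the ground energy $E'$ of $H'$:

$$
E'\le E_{\rm dec}-W\delta A+J+2W\sqrt M\le E_{\rm dec}-cM.
$$

Thus $\langle\Theta\rangle\ge cM$ in $\psi'$. At most $2z$ sites are within range of $D$, so Cauchy–Schwarz gives $\langle\Theta\rangle\le6J\|\sum_{x\in D}a_x\psi'\|$. Squaring and removing the diagonal terms, which total at most $2M$, we obtain

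$$
\sum_{x\ne y\in D}\langle a_x^\dagger a_y\rangle\ge cM^2. \tag{S5}
$$

**Step 3: coherence with the site $u$.** Write $X=X_u$. Deleting bonds cannot lower the ground energy, as one sees by using a nonnegative ground state of $H'+X$ as a trial state for $H'$. Hence $B=H'+X-E'$ is positive semidefinite, and $B\psi'=X\psi'$. Cauchy–Schwarz for the form $B$, applied to $\psi'$ and $X\psi'$, gives

$$
\langle X^2\rangle^2\le\langle X\rangle\,\big\langle X^3+X[H',X]\big\rangle\le C\langle X\rangle.
$$

The last bound uses $\sum_xt'_{ux}\le J$ and $\|[H',a_x]\|\le C$. Since $a_u^\dagger a_u+a_ua_u^\dagger\succeq1$, we also have

$$
X^2\succeq\frac{t^2}4\sum_{x\ne y\in D}a_x^\dagger a_y.
$$

By (S5), $\langle X^2\rangle\ge c$, and the lemma follows. ∎

# Part II. Worldlines and Long-Range Order

## S4. Worldlines: reduction to integer currents

Let $\psi$ be the $N$-particle ground state of $H$, with energy $E$. Expanding

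$$
1=\langle\psi|e^{-\beta(H-E)}|\psi\rangle \tag{S6}
$$

in powers of $T$ defines a probability measure on histories $n(s)$, $0\le s\le\beta$. With respect to the jump times, its density is

$$
e^{\beta E}\,\psi(n(0))\,\psi(n(\beta))\;e^{-\int V(n(s))\,ds}\prod_{\text{jumps }x\to y}t\sqrt{n_x(n_y+1)},
$$

where occupations are taken just before each jump. Specifying a jump inserts an operator of norm $2t$ between contractions $e^{-s(H-E)}$. Therefore

$$
\text{the expected density of }r\text{ distinct specified jumps is at most }(2t)^r. \tag{S7}
$$

**Cells and channels.** Cut time into slabs of length $\tau$, to be chosen later, with $\beta$ a multiple of $\tau$. A *cell* $v$ is a block together with a slab, and $D_v$ is its donor set. The cells form a three-dimensional cubic lattice, on which we measure distance in the maximum norm.

Each edge $e$ of this lattice receives an acceptor set $S_e$ and a time window $I_e$:

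- An edge leaving a block in the positive direction 1 or 2 uses that block's $S^1$ or $S^2$, and the common slab.
- An edge joining slabs $h$ and $h+1$ uses $S^3$ or $S^4$, according to the parity of $h$, and the union of the two slabs.

The sets $S_e\times I_e$ are disjoint. A *channel* $\alpha=(e,v)$, with $v$ an end of $e$, consists of the jumps from $D_v$ to $S_e$ during the slab of $v$.

**Marks.** A *slot* is a pair $(y,e)$ with $y\in S_e$. It is *active* if the only event at $y$ during $I_e$ is the arrival of a jump from one of the two channels of $e$. The weight of site $y$ then depends on the arrival time $s$ only through $e^{\eta s}$, where $\eta=\epsilon_y+Un_y$ and $|\eta|\le3W/2$. Mark each active slot independently with probability

$$
q=\inf_{s'\in I_e}e^{\eta(s'-s)}\ge1-3W\tau.
$$

Once this factor is included, the weight of a marked slot is independent of its arrival time.

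**Frames.** The *frame* of a marked history records $n(0)$, the marked slots, the departure sites and times of the jumps that feed them, and all other jumps. It omits only which departure feeds which marked slot. Let $m_e$ count the marked slots of edge $e$, and let $m_v$ count the departures in cell $v$ that feed marked slots.

Consider any bijection that assigns to each marked slot a departure in one of the two ends of its edge. It yields an allowed marked history with the same frame. Donor histories are unchanged, and each arrival moves inside a window containing no other event at its site. All these histories therefore have the same density.

Let $k_{e,v}$ be the number of marked slots of $e$ fed from $v$. The possible arrays form the set $\Omega_0$ of nonnegative integer solutions of

$$
k_{e,v}+k_{e,v'}=m_e\quad(e=\{v,v'\}),\qquad\sum_{e\ni v}k_{e,v}=m_v.
$$

Each array arises from $w(k)\prod_vm_v!$ bijections, where $w(k)=\prod_e\binom{m_e}{k_{e,v}}$. Given the frame, the law of $k$ is exactly

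$$
\pi(k)=w(k)\Big/\sum_{k'\in\Omega_0}w(k'). \tag{S8}
$$

We write $\mathbb E$ for the average over frames and potentials, with the indicator of $\mathcal G$ included.

**Sources.** For an oriented path or cycle $\Gamma$, define $k+\Gamma$ by moving one unit from $k_{e,v}$ to $k_{e,v'}$ at each step $v\to v'$.

Fix distinct cells $v_0,v_1$ in one slab. Define $\Omega_\pm$ like $\Omega_0$, but with $m_{v_1}$ replaced by $m_{v_1}\pm1$ and $m_{v_0}$ by $m_{v_0}\mp1$. Extend $\pi$ to these sets by (S8), keeping the same denominator. A path from $v_0$ to $v_1$ takes an array in $\Omega_0$ into $\Omega_+$, provided no entry becomes negative.

Let $S(v_1)=\bigcup_{e\ni v_1}S_e$ and

$$
G=t\sum_{x\in D_{v_0}}\sum_{y\in S(v_1)}a_y^\dagger a_x,\qquad\|G\|\le12JM.
$$

Insert $G$ once in (S6), at a time integrated over the slab. This defines a measure $P_G$ of total mass $\tau\langle G\rangle$ on histories with one *long jump*. The long jump belongs to no channel, and active slots are marked as before.

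Given a frame and $k\in\Omega_+$, distribute the marked slots among the cells according to $k$. Choose one of the $m_{v_1}+1$ slots assigned to $v_1$ and feed it by a long jump from a departure in $v_0$. Match the rest as usual. This produces $(m_{v_1}+1)\,w(k)\prod_vm_v!$ distinct histories, each of which determines the frame and $k$. Their $P_G$-density is at least the common density above, since only the factor $q\le1$ of the chosen slot is missing. Hence

$$
\mathbb E\Big[(m_{v_1}+1)\sum_{k\in\Omega_+}\pi(k)\Big]\le\tau\,\overline{\langle G\rangle}. \tag{S9}
$$

More generally, the sum restricted to any set of arrays is bounded by the $P_G$-mass of the histories they produce. In those histories, no other jump shares the slot of the long jump, and channel $\alpha$ has at most $k_\alpha$ marked jumps. Exchanging $v_0$ and $v_1$ gives the same statements for $\Omega_-$.

## S5. Worldlines: weak cells are rare

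Put $\lambda=\gamma\tau M$ and $K=\lfloor\lambda/2\rfloor$. A cell is *weak* for $k$ if some channel of an incident edge has $k_\alpha\le K$. It is *bad* if some such channel has $k_\alpha<K$.

**Lemma 2.** *Given $p>0$, one can choose $\tau$ so that the following holds for all large $R$ and $L$, with $C_0=\max(1,36J/\gamma)$. If a set $Y$ contains at most four cells over each block, then*

$$
\mathbb E\sum_{k\in\Omega_0}\pi(k)\,\mathbf 1[\text{all cells of }Y\text{ are weak}]\le p^{|Y|},
$$

$$
\mathbb E\,\mathbf 1[m_{v_0}\ge K]\sum_{k\in\Omega_-}\pi(k)\,\mathbf 1[\text{all cells of }Y\text{ are weak}]\le C_0\,p^{|Y|}.
$$

*Proof.* Greedily choose $Y'\subset Y$ whose blocks are at mutual distance at least 12, with $|Y'|\ge|Y|/(4\cdot23^2)$. Each weak cell has $k_\alpha\le K$ in one of at most 12 channels. Let $N_\alpha$ be the total number of jumps in that channel. One of three causes must apply. We bound the probability that $r$ specified channels, attached to different cells of $Y'$, all have the same cause.

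*(i) The donor set is atypical.* These events are independent, so the probability is at most $(2e^{-\delta^2M/2})^r$.

*(ii) The donor set is typical and $N_\alpha\le\lambda$.* The mean of $2^{-\sum N_\alpha}$ is the time-ordered product

$$
\langle\psi|\prod_he^{-\tau(\tilde H_h-E)}|\psi\rangle,
$$

where $\tilde H_h$ has the directed amplitudes of the $r_h$ specified channels in slab $h$ halved. Its Hermitian part $H'$ has amplitude $3t/4$ on the affected bonds. Evaluate $H'=H+(H'-H)$ in the ground state of $H'$, and apply Lemma 1 to each acceptor site of these channels. This gives $H'\ge E+\gamma Mr_h$, and hence

$$
\|e^{-s(\tilde H_h-E)}\|\le e^{-s\gamma Mr_h}\qquad(s\ge0).
$$

The mean is thus at most $e^{-\lambda r}$. By Markov's inequality, the probability is at most $(2/e)^{\lambda r}$.

*(iii) At least $\lambda/2$ jumps of the channel do not feed marked slots.* Such a jump either shares its slot with another jump, or feeds an active slot that was left unmarked. The acceptor sets of the specified channels are more than $R$ apart, so different channels involve different jumps. By (S7), the mean product of the $r$ counts is at most

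$$
\big[\,2tM^2\tau\,(2z\cdot2t\cdot2\tau+3W\tau)\,\big]^r\le(C\tau^2M)^r.
$$

The probability is therefore at most $(C\tau/\gamma)^r$.

Choose $\tau$ small and then $R$ large, so that all three bounds are at most $\varrho^r$ for a prescribed small $\varrho$. In any assignment of channels and causes, a third of the cells share one cause. The union bound gives $(36\varrho^{1/3})^{|Y'|}$, which is at most $p^{|Y|}$ for small $\varrho$.

For $\Omega_-$, pass to histories with a long jump as in Sec. S4. The same three causes apply. The extra operator insertion multiplies each bound by at most $12JM\tau$. Dividing by $m_{v_0}+1\ge K\ge\lambda/3$ gives the factor $C_0$. ∎

The condition on $Y$ reflects the quenched disorder: an atypical block stays atypical at all times. The routes below are designed to respect this condition.

## S6. Routes: construction and encounters

Give the cells coordinates $(i,j,h)$, with $h$ the time coordinate and $v_0$ at the origin. We use two kinds of routes from $v_0$ to $v_1=(n,j_*,0)$:

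- *Open routes* have $L'/4\le n\le L'/2$ and $|j_*|\le n/2$.
- *Closed routes* have $n=L'$ and $j_*=0$. For these we set $\Omega_\pm=\Omega_0$.

In both cases $v_0$ is at least $3\sqrt n$ slabs from the time boundaries.

Let $\Lambda_{r,m}(i)=\max(0,1-|2^{-r}i-m|)$ be a tent function, and define

$$
f(i)=\frac1{40}\sum_{r,m}2^{3r/4}\,\xi_{r,m}\,\Lambda_{r,m}(i).
$$

The $\xi_{r,m}$ are independent and uniform on $[-1,1]$. The sum runs over integers $r\ge0$ with $2^{3r/4}\le\sqrt n$, and over integers $m$ for which the tent is supported in $[0,n]$. Then $f(0)=f(n)=0$. Summing geometric series shows that $|f|\le\sqrt n/2$ and that $f$ is $\frac12$-Lipschitz.

With an independent copy $\tilde f$, define the markers

$$
\sigma_i=\big(i,\ \lfloor ij_*/n+f(i)\rfloor,\ \lfloor\tilde f(i)\rfloor\big),\qquad0\le i\le n.
$$

Consecutive markers are at distance one. Join them by a step in $i$, then a step in $h$ if needed, then a step in $j$ if needed. This is the route $\sigma$.

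**Lemma 3.** *Let $\sigma,\sigma'$ be independent routes, and let $\rho_i$ be the distance between $\sigma_i$ and $\sigma'_i$. There is an absolute constant $\theta>0$ such that*

$$
E_{\sigma,\sigma'}\exp\Big(\theta\sum_ie^{-\rho_i}\Big)\le2.
$$

*Proof.* Let $\mathcal F_{i_0}$ be generated by the coefficients of all tents that are nonzero somewhere on $[0,i_0]$. Suppose that $d=\min(i-i_0,n-i)\ge2$, and take the largest allowed $r$ with $2^{r+1}\le d$. Some tent of scale $r$ is at least $1/2$ at $i$ and is supported in $(i_0,n)$.

Integrate over this tent's coefficients in $f$ and $\tilde f$. Conditionally on everything else, $\sigma_i$ takes any given value with probability at most $40^2\,2^{-3r/2}$. Thus

$$
E[e^{-\rho_i}\mid\mathcal F_{i_0}]\le A_1(d^{-3/2}+n^{-1}),\qquad\sum_{i\ge i_0}E[e^{-\rho_i}\mid\mathcal F_{i_0}]\le A_2,
$$

where the $A_j$, here and below, are absolute constants. Ordering the indices and conditioning successively, as in Khas'minskii's lemma, gives $E(\sum_ie^{-\rho_i})^m\le m!\,A_2^m$. Take $\theta=1/(2A_2)$. ∎

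## S7. Routes: detours and the second moment

Project $\sigma$ onto the $(i,h)$ plane. If the route is open, continue the projection at $h=0$ until it closes around the torus. The *sheet* of $\sigma$ consists of all cells over this curve, with $j$ arbitrary. It is a two-dimensional square-lattice torus that contains $\sigma$ and has at most two cells over each block. Lemma 2 therefore applies to any subset of the union of two sheets.

Call two cells of a sheet $*$-adjacent if they are nearest or diagonal neighbors in it. For $k\in\Omega_0$, let $B(\sigma,k)$ be the union of the $*$-clusters of bad cells in the sheet that meet $\sigma$. The *corridor* consists of the cells outside $B$ that lie on $\sigma$ or are $*$-adjacent to $B$. It contains no bad cell.

We say that $(\sigma,k)$ *succeeds* if every cluster of $B$ has fewer than $\sqrt n$ cells and the corridor contains

- a self-avoiding path from $v_0$ to $v_1$, for an open route;
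- a simple cycle with nonzero winding in direction 1, for a closed route.

On success, let $\Gamma(\sigma,k)$ be the first such oriented path or cycle in a fixed ordering. It depends only on $\sigma$ and $B$. For $k'\in\Omega_+$, define

$$
Q(k')=E_\sigma\sum_{k\in\Omega_0}\pi(k)\,\mathbf 1[\text{success},\ k+\Gamma(\sigma,k)=k'].
$$

**Lemma 4.** *For a sufficiently small absolute $p$, with $\tau$ chosen by Lemma 2 and $R,L$ large,*

$$
\mathbb E\sum_{k'}Q(k')\ge\frac12,\qquad\mathbb E\sum_{k'}\frac{Q(k')^2}{\pi(k')}\le2C_0.
$$

*Proof.* **Step 1: success is likely.** We use Kesten's boundary theorem [16]. It states that, for a finite $*$-connected subset of $\mathbb Z^2$, the vertices $*$-adjacent to it that lie in the infinite nearest-neighbor component of its complement form a nearest-neighbor connected set.

Suppose that all clusters of $B$ have fewer than $\sqrt n$ cells and that none contains or surrounds an endpoint. Lift the sheet to the plane and follow $\sigma$. Just before entering a cluster, follow its outer boundary to the cell just after the last visit of $\sigma$ to that cluster. Both cells lie in the infinite component, because each is joined to an endpoint while avoiding the cluster. Repeating this gives a walk in the corridor, from which the required path or cycle can be extracted.

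A graph of bounded degree has at most exponentially many connected sets of a given size through a given vertex. By Lemma 2, failure therefore has weight at most

$$
3(n+1)(A_3p)^{\sqrt n}+2\sum_{s\ge1}(2s+1)^2(A_3p)^s.
$$

This is below $1/4$ for small $p$. Since the probability of $\mathcal G$ tends to one, the first claim follows.

**Step 2: cancellation of weights.** Expand $Q^2$ using independent routes $\sigma,\sigma'$. Each term has $k_1+\Gamma=k'=k_2+\Gamma'$, where $\Gamma=\Gamma(\sigma,k_1)$ and $\Gamma'=\Gamma(\sigma',k_2)$. Put

$$
k''=k_1-\Gamma'=k_2-\Gamma.
$$

On $\Gamma'$ the entries of $k_2$ are at least $K\ge1$, and elsewhere $k''=k_1$. Thus $k''\in\Omega_-$.

The ratio $\pi(k_1)\pi(k_2)/[\pi(k')\pi(k'')]$ factorizes over edges. An edge not shared by $\Gamma$ and $\Gamma'$ contributes exactly one. An edge traversed in opposite directions contributes at most one, by log-concavity of the binomial coefficients. An edge traversed in the same direction contributes

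$$
\frac{\binom mj^2}{\binom m{j-1}\binom m{j+1}}=\Big(1+\frac1j\Big)\Big(1+\frac1{m-j}\Big)\le e^{2/K},
$$

since $j\ge K$ and $m-j\ge K$. With $|\Gamma\cap\Gamma'|$ the number of shared cells, we obtain

$$
\frac{\pi(k_1)\pi(k_2)}{\pi(k')}\le\pi(k'')\,e^{2|\Gamma\cap\Gamma'|/K}. \tag{S10}
$$

**Step 3: counting preimages.** Fix $\sigma,\sigma'$ and $k''$. Split the $k''$-weak cells of the two sheets into *components*, joining cells at distance at most two. Let $Y$ be the union of the components that come within distance one of both routes.

The entries of $k_1$ and $k_2$ differ from those of $k''$ by at most one. A cell that is bad for either is therefore weak for $k''$. So $B(\sigma,k_1)$ lies in components that meet $\sigma$, and every cell of $\Gamma$ is on $\sigma$ or within distance one of such a component. The same holds for $\Gamma'$ and $\sigma'$.

A component that meets $\sigma$ but is not in $Y$ is consequently disjoint from $\Gamma'$. Its cells are bad for $k_1$ exactly when they are bad for $k''$. Specifying which cells of $Y$ are bad for $k_1$ thus determines $B(\sigma,k_1)$, and hence $\Gamma$. Doing the same for $k_2$ determines $\Gamma'$, and then $k_1$ and $k_2$ are known. At most $4^{|Y|}$ pairs $(k_1,k_2)$ therefore lead to $k''$.

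Distinct components are at distance at least three. Hence every cell of $\Gamma\cap\Gamma'$ lies in $\sigma\cap\sigma'$ or within distance one of $Y$, and

$$
|\Gamma\cap\Gamma'|\le|\sigma\cap\sigma'|+27|Y|.
$$

Take $R$ large enough that $e^{54/K}\le2$. Then (S10) gives

$$
\sum_{k'}\frac{Q(k')^2}{\pi(k')}\le E_{\sigma,\sigma'}\Big[e^{2|\sigma\cap\sigma'|/K}\sum_{k''\in\Omega_-}\pi(k'')\,8^{|Y|}\Big]. \tag{S11}
$$

For open routes $Q$ vanishes unless $m_{v_0}\ge K$, so we may insert that indicator on the right.

**Step 4: summing over components.** Consider all subsets $Z$ of the two sheets that are connected in the sense of Step 3 and come within distance one of both routes. Bound $8^{|Y|}$ by the sum, over families of disjoint such sets, of $\prod_Z8^{|Z|}\mathbf 1[\text{all cells of }Z\text{ are weak}]$. By Lemma 2, the $\mathbb E$-average of the inner sum in (S11) is at most

$$
C_0\prod_Z\big(1+(8p)^{|Z|}\big)\le C_0\exp\sum_Z(8p)^{|Z|}.
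$$

A set $Z$ of size $s$ comes within distance two of some markers $\sigma_i$ and $\sigma'_{i'}$. These markers are within distance $2s+2$ of each other, so $\rho_i\le4s+4$. For small $p$ it follows that

$$
\sum_Z(8p)^{|Z|}\le\sum_i\ \sum_{s\ge\max(1,\,\rho_i/4-1)}(A_4p)^s\le A_5\sqrt p\,\sum_ie^{-\rho_i}.
$$

Also $|\sigma\cap\sigma'|\le3\sum_i\mathbf 1[\rho_i\le2]\le3e^2\sum_ie^{-\rho_i}$.

Choose $p$ with $A_5\sqrt p\le\theta/2$, then $\tau$ by Lemma 2, and then $R$ with $6e^2/K\le\theta/2$. Lemma 3 now gives the second claim. ∎

The constants $\gamma$, $\tau$ and $C_0$ depend only on $U,J,W$.

## S8. Proof of Theorem 2: condensate fraction

Use open routes. The measure $Q$ vanishes unless $m_{v_1}\ge K$. Cauchy–Schwarz, Lemma 4 and (S9) give

$$
\frac14\le\Big(\mathbb E\sum_{k'}\frac{Q(k')^2}{\pi(k')}\Big)\Big(\mathbb E\,\mathbf 1[m_{v_1}\ge K]\sum_{k'\in\Omega_+}\pi(k')\Big)\le\frac{2C_0\tau}{K}\,\overline{\langle G\rangle}.
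$$

Since $K\ge\gamma\tau M/3$ and $t\le J/M$,

$$
\sum_{x\in D_{v_0}}\sum_{y\in S(v_1)}\overline{C_{xy}}\ge\frac{\gamma}{24C_0J}\,M^2.
$$

Open routes connect at least $cL'^4$ ordered pairs of blocks. When we sum over these pairs, each pair of sites appears at most twice. All $C_{xy}$ are nonnegative and $L'^2M\ge cN$, so $\sum_{x,y}\overline{C_{xy}}\ge cN^2$. Testing $C_{xy}$ on the constant vector gives $n_0\ge N^{-2}\sum_{x,y}C_{xy}$. This proves the first assertion.

## S9. Proof of Theorem 2: superfluid stiffness

Let $\mathcal X$ be the total displacement of all jumps in direction 1. We first record the ground-state form of the winding-number formula [17]. The mean of $e^{i\phi\mathcal X}$ is $\langle\psi|e^{-\beta(H(\phi)-E)}|\psi\rangle$. Write $H(\phi)=H+\phi H_1+\frac12\phi^2H_2+\cdots$. Since $\psi$ is real, $\langle H_1\rangle=0$, and expansion to second order gives

$$
\frac{\operatorname{Var}\mathcal X}\beta=\langle H_2\rangle-2\int_0^\beta\Big(1-\frac s\beta\Big)\langle H_1e^{-s(H-E)}H_1\rangle\,ds.
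$$

This lies between zero and $\|H_2\|$. As $\beta\to\infty$ it tends to $E''(0)$, by second-order perturbation theory. Dominated convergence at fixed $L$ yields

$$
\overline{\rho_s}=\lim_{\beta\to\infty}\frac{\overline{\operatorname{Var}\mathcal X}}{\beta L^2}. \tag{S12}
$$

A frame fixes all departure and arrival sites. Given the frame, $\mathcal X$ therefore depends only on how many jumps cross the seam of the torus:

$$
\mathcal X=\text{const}-L\sum_{e\ \text{across the seam}}k_{e,v(e)},
$$

where $v(e)$ is the end of $e$ in the first column of blocks. Adding a cycle of nonzero winding changes $\mathcal X$ by at least $L$ in absolute value.

For a closed route, every successful cycle stays in the *tube* of cells within distance $3\sqrt{L'}$ of the straight axis through $v_0$. For large $\beta$, the space-time lattice contains at least $\beta/(100\tau)$ disjoint tubes.

Condition on the frame and on $k$ at all edges not internal to a tube. The weight (S8) factorizes over edges, and each vertex constraint involves at most one tube. The tubes are thus conditionally independent. Let $F_\nu(k)$ be the contribution of tube $\nu$ to $\mathcal X$, minus its conditional mean. The law of total variance gives

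$$
\overline{\operatorname{Var}\mathcal X}\ge\sum_\nu\mathbb E\sum_{k\in\Omega_0}\pi(k)F_\nu(k)^2.
$$

A cycle inside tube $\nu$ leaves the conditioned data unchanged. On success, therefore, $|F_\nu(k)|+|F_\nu(k+\Gamma)|\ge L$. Average this inequality and apply Cauchy–Schwarz with Lemma 4, as in the Hammersley–Chapman–Robbins bound:

$$
\frac L2\le\mathbb E\sum_k\big(\pi(k)+Q(k)\big)|F_\nu(k)|\le\big(1+\sqrt{2C_0}\big)\Big(\mathbb E\sum_k\pi(k)F_\nu(k)^2\Big)^{1/2}.
$$

Squaring, summing over the tubes and using (S12), we conclude that

$$
\overline{\rho_s}\ge\frac1{400\,\tau\,(1+\sqrt{2C_0})^2}.
$$

The right side is independent of $L$ and $R$. This completes the proof of Theorem 2. ∎
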